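\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{defi*}{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Conjugate points and tightness]{Conjugate points and tightness for three-dimensional contact sub-Riemannian manifolds}
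\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed three-dimensional contact sub-Riemannian manifold on which every geodesic has a pair of conjugate points is covered by the standard contact sphere. No symmetry, pinching or injectivity radius bound is assumed. In particular, a lower bound on the canonical curvatures implies tightness. We also prove that every sub-Riemannian metric on a closed overtwisted three-manifold has a stable contractible closed geodesic, no longer than the boundary of any overtwisted disk. The proofs minimize length among Legendrian links that violate the Khovanov bound on the Thurston--Bennequin number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A contact structure $\xi=\ker\omega$ on a three-manifold is \emph{overtwisted} if some embedded disk has Legendrian boundary with Thurston--Bennequin number $\tb=0$. We call such a disk overtwisted. If there is none, $\xi$ is \emph{tight}. Tightness is hard to verify, and Etnyre, Komendarczyk and Massot \cite{EKM12,EKM16} began the programme of deducing it from the geometry of a compatible Riemannian metric.

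Agrachev, Baranzini, Bellini and Rizzi \cite{ABBR} proposed to use sub-Riemannian metrics, whose geodesics are Legendrian. They estimated the size of tight tubes around a Reeb orbit by means of contact Jacobi curves. Their estimates stop at the injectivity radius of the orbit, and their global theorem requires the Reeb flow to be isometric. This leaves open whether the geodesic flow of a general sub-Riemannian metric can certify that a whole manifold is tight. We show that it can, and that ordinary conjugate points suffice.

Throughout, $(M,\omega,g)$ is a closed connected three-dimensional contact sub-Riemannian manifold. Thus $g$ is a smooth metric on $\xi=\ker\omega$, and $\omega$ is normalized so that $d\omega|_\xi$ is the area form. We write $\tM$ for the universal cover and $\ell$ for length. A \emph{geodesic} is the projection of a trajectory of the sub-Riemannian Hamiltonian $H$ on the level $\{2H=1\}$. It need not be minimizing.

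\subsection{A contact sphere theorem}

Our main result is the following.

\begin{theoremintro}[Conjugate points imply tightness]\label{thm:A}
If every geodesic $\gamma:\R\to M$ has a pair of conjugate points, then $(\tM,\xi)$ is contactomorphic to the standard contact sphere $S^3$.
\end{theoremintro}

The hypothesis is open in $g$ (Lemma \ref{lem:conj}), and it holds for the standard metric on $S^3$. Therefore \emph{a contact structure on $S^3$ is tight if and only if it carries a sub-Riemannian metric all of whose geodesics have conjugate points}. An overtwisted disk has the same effect on geodesics as an infinite fundamental group: it forces a complete geodesic without conjugate points.

Let $R_a,R_c$ be the canonical curvatures, regarded as functions on $\{2H=1\}$, in the notation of \cite{ABBR}.

\begin{corollaryintro}[Tightness with curvature bounded below]\label{cor:B}
Suppose that, for some constant $t\ge0$,
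\[
tR_a+R_c>t^2\qquad\text{on }\{2H=1\}.
\]
Then $(\tM,\xi)$ is contactomorphic to the standard contact sphere.
\end{corollaryintro}

For K-contact structures $R_c=0$ and $R_a=h_0^2+\kappa$, where $h_0$ is the Reeb component of the covector and $\kappa$ is the transverse curvature \cite{AL}. So the condition holds when $\kappa>0$. Compact quotients of the Heisenberg group show that the inequality has to be strict.

\subsection{Stable closed geodesics}

A closed geodesic, possibly iterated, is \emph{stable} if the second variation of length among closed horizontal curves is non-negative. The next result applies to every fundamental group.

\begin{theoremintro}[Overtwisted disks force stable geodesics]\label{thm:C}
Suppose that $\tM$ contains an overtwisted disk $D$.
\begin{enumerate}[(i)]
\item $\tM$ contains a stable closed geodesic of length at most $\ell(\partial D)$.
\item If $\tM$ is compact and $g$ is generic, then $\tM$ contains stable closed geodesics of arbitrarily large length.
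\end{enumerate}
\end{theoremintro}

In particular, $\xi$ is universally tight as soon as one metric has no stable contractible closed geodesic. This is a sub-Riemannian counterpart of Hofer's theorem \cite{Hofer} on contractible Reeb orbits. Part (i) also bounds the perimeter of all overtwisted disks from below, wherever they lie.

\subsection{The Khovanov defect}

It is natural to try to shorten the boundary of an overtwisted disk. The difficulty is that the curve may run into itself. We enlarge the class of competitors to one that is preserved when colliding strands are suitably reconnected.

\begin{defi*}
The \emph{defect} of a Legendrian link $\Lambda\subset\tM$ is
\[
v(\Lambda):=\tb(\Lambda)+\max\{i-j\mid Kh^{i,j}(\Lambda;\mathbb Q)\ne0\},
\]
where $i$ and $j$ are the homological and quantum degrees of Khovanov homology. We set
\[
L_n:=\inf\{\ell(\Lambda)\mid v(\Lambda)\ge n\}.
\]
\end{defi*}

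Section \ref{sec:defect} explains how links in $\tM$ are regarded as links in $S^3$. Ng \cite{Ng} proved that $v\le0$ for the standard contact structure, whereas the boundary of an overtwisted disk has $v=1$.

\begin{theoremintro}[Shortest links are geodesic]\label{thm:D}
Let $\tM$ be overtwisted. Let $n\ge1$, with $n=1$ if $\tM$ is not compact. Then $0<L_n<\infty$, and some minimizing sequence converges as varifolds to a finite sum $\sum m_i\gamma_i$ of prime closed geodesics with positive integer multiplicities.
\end{theoremintro}

Theorem \ref{thm:A} comes from the growth of $L_n$. Suppose that the metric is generic and that all long closed geodesics are unstable. Then the $\gamma_i$ belong to a finite list, and $L_n$ grows at least linearly. On the other hand, $k$ parallel copies of a link have at least $k$ times its defect, and we can reconnect them into a cable that is shorter by a fixed factor. This makes $L_n$ sublinear along a subsequence, a contradiction.

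\subsection{Comparison with the state of the art}

For compatible Riemannian metrics, a contact sphere theorem was proved under $4/9$-pinching in \cite{EKM12}, and under $1/4$-pinching by Ge and Huang \cite{GH}. These proofs use holomorphic curves, and need two-sided curvature bounds to control convexity and injectivity radii. Theorem \ref{thm:A} uses no such control. Its hypothesis concerns sub-Riemannian geodesics, and we make no claim about Riemannian curvature conditions.

In the sub-Riemannian setting, \cite[Thm.~C]{ABBR} gives a tight tube under two-sided bounds on $R_a$ and $R_c$. Lower bounds on these curvatures were known to produce conjugate points and Bonnet--Myers theorems \cite{BR,ABR}. Corollary \ref{cor:B} shows that such a bound also determines the contact structure of $\tM$. Closed geodesics spiralling around Reeb orbits were constructed in \cite{CdV}. They exist for tight and overtwisted structures alike, so the content of Theorem \ref{thm:C} is stability.

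Several ideas have precedents. Angenent \cite{Ang} used knot types to find closed geodesics on surfaces. The idea that only geodesics of index zero should obstruct a Bennequin-type inequality was suggested by the holomorphic curve counts of \cite{EENS,ES}, which are not used here. Our regularity theory is modelled on that of Allard and Almgren \cite{AA} for geodesic networks, and monotonicity formulas for Legendrian surfaces appear in \cite{SW,Riv}. From link homology we use the theorems of Ng \cite{Ng} and of Batson and Seed \cite{BS}.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects facts on geodesics, and Section \ref{sec:defect} the properties of the defect. Theorem \ref{thm:D} is proved in Section \ref{sec:min}. Section \ref{sec:cables} contains the two growth estimates, and Section \ref{sec:proofs} the remaining proofs. Generic metrics are treated in Appendix \ref{app}.

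\section{Preliminaries}\label{sec:prelim}

We refer to \cite{ABB} for sub-Riemannian geometry and to \cite{Geiges} for contact topology. We write $d$ for the sub-Riemannian distance and $B_r(p)$ for its balls.

\subsection{Contact vector fields}

Every smooth function $f$ determines a unique vector field $Z_f$ which preserves $\xi$ and satisfies $\omega(Z_f)=f$. The value $Z_f(p)$ depends bijectively on $f(p)$ and $df|_{\xi_p}$. For a contact vector field $Z$ and a unit vector $e\in\xi$, put
\[
q_Z(e):=\tfrac12(\mathcal L_Zg)(e,e),\qquad q_f:=q_{Z_f}.
\]
This is a function on the bundle $P\xi$ of unoriented horizontal directions. The first variation of the length of a horizontal curve $c$ under $Z$ is $\int q_Z(\dot c)\,ds$. Along a geodesic $\gamma$ with lift $\lambda$,
\begin{equation}\label{eq:momentum}
\frac{d}{ds}\langle\lambda,Z\rangle=q_Z(\dot\gamma).
\end{equation}
The Reeb field is $Z_1$, so $h_0:=\langle\lambda,Z_1\rangle$ has bounded derivative along geodesics.

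\subsection{Standard charts and blow-ups}

A \emph{standard chart} at $p$ is a chart centred at $p$ in which $\omega=dz+\frac12(x\,dy-y\,dx)$ and $g$ agrees at the origin with the Heisenberg metric $dx^2+dy^2$. Locally we obtain these charts from a single Darboux chart, by left translations and linear symplectic maps that depend smoothly on $p$. Set
\[
w:=x^2+y^2+4iz.
\]
The \emph{gauge} $|w|^{1/2}$ is Lipschitz for $d$ and comparable with $d(p,\cdot)$. Its small level sets are smooth spheres.

The dilation field $Z=x\partial_x+y\partial_y+2z\partial_z$ vanishes at $p$ and has $q_Z>0$ near $p$. By \eqref{eq:momentum}, there is $\ell_0>0$ such that \emph{no geodesic returns to its initial point before time $\ell_0$}. This constant is locally uniform in $g$.

Given a convergent sequence $p_i$ and scales $r_i\to0$, the \emph{blow-up} is obtained by composing the standard chart at $p_i$ with $(x,y,z)\mapsto(r_ix,r_iy,r_i^2z)$ and dividing lengths by $r_i$. The metrics converge smoothly on compact sets to the Heisenberg metric, the distances converge, and $h_0$ becomes $r_ih_0$. Moving the centres by $O(r_i)$ changes the limit by a left translation. We pass to subsequences freely.

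Heisenberg geodesics with $h_0=0$ are horizontal lines, and have no conjugate points. If $h_0\neq0$, the direction rotates with speed $|h_0|$, and conjugate points occur after time $2\pi/|h_0|$.

\subsection{Tubes and the second variation}

An embedded Legendrian arc or knot has a neighbourhood with coordinates $(x,y,z)$ in which a given contact form is $dz-y\,dx$ and the curve is the axis $y=z=0$, with arclength $x$. We call it a \emph{tube}. A Legendrian curve in a tube is described by its front in the $(x,z)$-plane. By a \emph{graph} we mean a curve $(x,u'(x),u(x))$. A \emph{slice} of a link is a transverse intersection with a plane $\{x=\mathrm{const}\}$ inside the tube.

Reparametrizations of $x$ lift to contactomorphisms, and the contractions $(y,z)\mapsto(ty,tz)$ are contactomorphisms. They give the following operation, which we call \emph{squeezing}. Let $J$ be a compact interval or the whole circle, and suppose that a slice over an interior point of $J$ has $N$ points. Over a small interval around that point the link consists of $N$ graphs. Stretch this interval over almost all of $J$, compress its complement, and then contract. As $t\to0$, length tends to the total variation of $x$. Over $J$, the link then consists of $N$ graphs, as close to the axis as we like, and a remainder of arbitrarily small length.

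Now take a tube for $\omega$ along a geodesic, using an immersed tube if the geodesic is not embedded. The length of a graph is $\int F(x,u,u',u'')\,dx$, where $F_{u''u''}=1$ on the axis by the normalization of $\omega$. Nearby geodesics solve the fourth-order Euler--Lagrange equation. In particular, two distinct germs of geodesics through a point meet only at that point.

Let $Q(u)$ be the second variation of length at $u=0$. Two times are conjugate exactly when some non-zero solution of the Euler--Lagrange equation of $Q$ has $u=u'=0$ at both. By Jacobi's criterion, an open segment contains a conjugate pair if and only if $Q(u)<0$ for some compactly supported $u$. A closed geodesic of length $T$ is stable if $Q\ge0$ on $T$-periodic functions. In that case its open segments of length $T$ contain no conjugate pair.

\begin{lemma}\label{lem:conj}
Let $g_j\to g$ smoothly. Let $\gamma_j$ be geodesics of $g_j$ on $M$ with no conjugate pair in $(-a_j,a_j)$, where $a_j\to a\in(0,\infty]$. Then their initial covectors are bounded, and no limit geodesic has a conjugate pair in $(-a,a)$.
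\end{lemma}

\begin{proof}
The existence of a compactly supported $u$ with $Q(u)<0$ is an open condition on the metric and the covector. This proves the second assertion. If $|h_0|\to\infty$ at time zero, the blow-up at scale $1/|h_0|$ is a Heisenberg geodesic with conjugate points, which contradicts the same openness.
\end{proof}

\begin{example}
For the standard overtwisted metric on $\R^3$ of \cite{ABBR}, we have $2H=p_r^2+W(r)^2$ in cylindrical coordinates. Here $W=c\,r^{-1}\cos(r^2/2+c')$, and $c,c'$ are constants of motion. Choose them so that $W=1$ and $W'=0$ at $r=\sqrt{2\pi}$. Then $W''=r^{-2}-r^2$ there. So the boundary of the standard overtwisted disk is a closed geodesic, with $Q(u)=\int (u'')^2+(2\pi-\frac1{2\pi})(u')^2$. It has no conjugate points, and all its iterates are stable.
\end{example}

We identify closed geodesics that differ by a shift or reversal of time. The next lemma, proved in Appendix \ref{app}, fixes the meaning of \emph{generic}.

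\begin{lemma}\label{lem:generic}
For a $C^\infty$-residual set of metrics on $\xi$, the form $Q$ is non-degenerate for every closed geodesic, and the prime closed geodesics are embedded and pairwise disjoint.
\end{lemma}

These properties pass from $M$ to $\tM$.

\section{The defect of a Legendrian link}\label{sec:defect}

By the prime decomposition and geometrization \cite{MT}, every compact subset of $\tM$ lies in a \emph{punctured sphere}, that is, a copy of $S^3$ with finitely many balls removed. Filling in the balls turns a link in $\tM$ into a link in $S^3$, oriented by $\omega\wedge d\omega$. By Alexander's theorem, the resulting framed link type does not depend on the punctured sphere. Thus $v$ is well defined, and is invariant under Legendrian isotopies and deck transformations. The empty link has $v=0$.

Here is a description of $v$ which shows that no orientation of the link is needed. Choose a diagram $\mathcal D$ whose blackboard framing is the contact framing. Khovanov's complex $C(\mathcal D)$ \cite{Kh} is a sum over the resolutions of $\mathcal D$, with one tensor factor $\mathbb Q[X]/(X^2)$ for each circle. Give $1$ degree $-1$ and $X$ degree $1$, with no further shift. The differential has degree one, and $v$ is the top degree in which the homology is non-zero.

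Consider a Legendrian curve with a double point at which the tangent lines differ. Project locally along a contact vector field transverse to $\xi$. Pushing one branch up or down gives two links $\Lambda_\pm$. The two planar smoothings of the crossing lift to Legendrian links $\Lambda_0$ and $\Lambda_\infty$, provided each corner is rounded with zero net change of area. We call them the \emph{reconnections}. Their lengths can be made arbitrarily close to that of the original curve.

\begin{prop}\label{prop:v}
The defect has the following properties.
\begin{enumerate}[(i)]
\item $v\le0$ for Legendrian links in the standard contact $\R^3$.
\item $v$ is additive on split unions.
\item $v(\Lambda_\pm)\le\max\{v(\Lambda_0),v(\Lambda_\infty)\}$.
\item $v(\Lambda^1\cup\dots\cup\Lambda^k)\ge\sum_i v(\Lambda^i)$ for disjoint Legendrian links $\Lambda^i$.
\end{enumerate}
\end{prop}

\begin{proof}
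Item (i) is \cite[Cor.~2]{Ng}, and (ii) is the K\"unneth formula.

In (iii), the contact framing is the blackboard framing of the local projection. So the links have diagrams that agree away from one crossing. The complex of one smoothing is a subcomplex of that of the crossing, and the quotient is the complex of the other smoothing. Both maps preserve our grading, and the long exact sequence gives the inequality.

For (iv), give the sublinks distinct rational weights. Batson and Seed \cite[Thm.~1.1 and \S\S2--3]{BS} deform the differential of $C(\mathcal D)$ to a filtered differential, still of degree one, whose associated graded is Khovanov's. Hence the deformed homology vanishes in degrees above $v(\Lambda^1\cup\dots\cup\Lambda^k)$. Changing a crossing between different sublinks does not change the deformed complex. The isomorphism identifies equal resolutions, so it preserves our grading. The deformed homology is therefore the Khovanov homology of the split union of the framed links $\Lambda^i$, and (ii) applies.
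\end{proof}

\begin{corollary}\label{cor:front}
Two adjacent parallel strands of a front can be replaced locally by a crossing, or by a right cusp followed by a left cusp. At least one of these replacements does not decrease $v$.
\end{corollary}

\begin{proof}
Move the strands to a quadratic tangency. The two replacements are the reconnections of the resulting double point.
\end{proof}

\section{Shortest links with prescribed defect}\label{sec:min}

In this section we prove Theorem \ref{thm:D}. By Proposition \ref{prop:v}(iv), the union of $n$ Reeb push-offs of the boundary of an overtwisted disk has $v\ge n$. Thus $L_n<\infty$.

\subsection{The limit varifold}

A horizontal curve defines a measure on $P\xi$, namely arclength carried by its tangent directions. By a \emph{varifold} we mean a measure on $P\xi$, and convergence is weak convergence.

We use the following \emph{deletion principle}. If a small gauge sphere misses a link, the part inside it can be deleted without decreasing $v$. This follows from Proposition \ref{prop:v}(i) and (ii).

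\begin{lemma}\label{lem:limit}
There is a minimizing sequence $\Lambda_j$ that converges to a compactly supported varifold $V$ of mass $L_n>0$. Let $\mu$ be the projection of $V$ to $\tM$, and let $\Sigma$ be the support of $\mu$. We may assume that $\sup_{q\in\Lambda_j}d(q,\Sigma)\to0$. Moreover $\mu(B_r(p))\ge r/C$ for all $p\in\Sigma$ and small $r$.
\end{lemma}

\begin{proof}
We first keep the sequence in a compact set. If $\tM$ is not compact, then $n=1$, and by additivity we may take each $\Lambda_j$ non-split. Then $\Lambda_j$ either lies in a small gauge ball, or meets every small gauge sphere centred on it. In the second case it has a definite length in each unit ball centred on it. In both cases it is covered by boundedly many unit balls. After applying deck transformations and passing to a subsequence, a non-empty part of $\Lambda_j$ stays in a fixed punctured sphere and the rest leaves every compact set. Since $\Lambda_j$ is non-split, the rest is empty.

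Let $V$ be a subsequential limit. For fixed $\varepsilon>0$, the length of $\Lambda_j$ outside the $\varepsilon$-neighbourhood of $\Sigma$ tends to zero. For large $j$, each point of $\Lambda_j$ at distance at least $2\varepsilon$ from $\Sigma$ is therefore enclosed by a small gauge sphere that misses $\Lambda_j$. Deletion and a diagonal argument give $\sup_{q\in\Lambda_j} d(q,\Sigma)\to0$. They also give $V\ne0$, since the empty link has $v=0$.

Finally, let $p\in\Sigma$. For large $j$, the link meets every gauge sphere about $p$ with radius in $(r/2,r)$. Otherwise deletion would produce a competitor shorter than $L_n$. The lower bound follows because the gauge is Lipschitz.
\end{proof}

We fix $V$. An \emph{approximating sequence} is any sequence of links with $v\ge n$ that converges to $V$ and lies in shrinking neighbourhoods of $\Sigma$. Contact flows preserve $v$, so they cannot decrease the mass of $V$. In particular $V$ is \emph{stationary}:
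\begin{equation}\label{eq:stat}
\int q_f\,dV=0\qquad\text{for every smooth }f.
\end{equation}

\subsection{A monotonicity formula}

Work in a standard chart at $p$. Regard a horizontal direction $e$ as a complex number of modulus one, and put $\zeta:=(x+iy)\bar e$. For $\varepsilon\ge0$ define
\[
\cE_{p,\varepsilon}:=\Re\left(\frac1{(w+\varepsilon^2)^{1/2}}-\frac{\zeta^2}{(w+\varepsilon^2)^{3/2}}\right),\qquad \cE_p:=\cE_{p,0}.
\]
Let $\vartheta:=\arg(w+\varepsilon^2)\in[-\frac\pi2,\frac\pi2]$. Since $|\zeta|^2=\Re w$, we have
\[
\cE_{p,\varepsilon}\ge|w+\varepsilon^2|^{-1/2}\left(\cos\tfrac\vartheta2-\cos\vartheta\right)\ge0.
\]
The first inequality is strict if $\varepsilon>0$. Away from the origin, $\cE_p$ vanishes exactly when $z=0$ and $e$ is radial, that is, on the directions tangent to horizontal lines through the origin. Let $\chi_p$ be a fixed cut-off function of the chart, equal to one near the origin.

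\begin{lemma}\label{lem:mono}
We have $\mu(B_r(p))\le Cr$. The function $I(p):=\int\chi_p\,\cE_p\,dV$ is finite and lower semicontinuous.
\end{lemma}

\begin{proof}
Regard $e$ and its rotation $Je$ by a right angle as left-invariant fields. For the Heisenberg metric, the horizontal part of $Z_f$ is $J\nabla f$, so $q_f(e)=-e\bigl((Je)f\bigr)$. We compute
\[
ew=2\zeta,\qquad (Je)w=-2i\zeta,\qquad e\zeta=1.
\]
For $f=\Im\sqrt{w+\varepsilon^2}$, with $0<\varepsilon\le1$, this gives
\[
q_f(e)=e\bigl(e\Re\sqrt{w+\varepsilon^2}\bigr)=\cE_{p,\varepsilon}.
\]
The field $Z_f$ is uniformly bounded, and the second horizontal derivatives of $f$ are $O(|w|^{-1/2})$. The metric $g$ differs from the Heisenberg metric by a smooth tensor of size $O(|w|^{1/2})$. For $g$ we therefore have $q_{\chi_pf}=\chi_p\cE_{p,\varepsilon}+O(1)$, uniformly in $p$ and $\varepsilon$. By \eqref{eq:stat},
\[
\int\chi_p\,\cE_{p,\varepsilon}\,dV\le C.
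\]
By homogeneity, $\cE_{p,\varepsilon}\ge c/\varepsilon$ on $B_\varepsilon(p)$, which gives the mass bound. In particular $\mu$ has no atoms. Fatou's lemma gives both assertions on $I$.
\end{proof}

By the two mass bounds, blow-ups of $V$ at points of $\Sigma$ exist and are non-zero, and the supports converge locally in the Hausdorff sense. The blow-ups are stationary for the Heisenberg metric. Also, $\mu$ is comparable with the one-dimensional Hausdorff measure on $\Sigma$.

\subsection{Arcs and slices}

\begin{lemma}\label{lem:arc}
If $\Sigma\cap U$ is homeomorphic to an open interval for some open set $U$, then $V$ is a constant multiple of a geodesic in $U$.
\end{lemma}

\begin{proof}
The arc has finite length, so it is a horizontal curve $c(s)$ parametrized by arclength. Disintegrate $V=\int V_s\,ds$. The mass $\theta(s)$ of $V_s$ lies between two positive constants. For $f$ compactly supported in $U$, let
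\[
P_s(f):=\int_{\sigma<s}\int q_f\,dV_\sigma\,d\sigma.
\]

Suppose that $Z_f(c(s))=0$. Then $f=O(r^2)$ on $B_r(c(s))$, and its horizontal gradient is $O(r)$ there. If $\chi$ is a cut-off at $c(s)$ of scale $r$, then $q_{\chi f}$ is bounded, so $P_s(\chi f)=O(r)$. Near $\Sigma$, the function $(1-\chi)f$ is a sum of two functions supported on the two sides of $c(s)$. Hence $P_s((1-\chi)f)=0$ by \eqref{eq:stat}. Letting $r\to0$ gives $P_s(f)=0$.

It follows that $P_s(f)=\langle\lambda(s),Z_f\rangle$ for a covector $\lambda(s)$ at $c(s)$. The curve $\lambda$ is Lipschitz, and for almost every $s$,
\begin{equation}\label{eq:ode}
\frac d{ds}\langle\lambda,Z_f\rangle=\int q_f\,dV_s\qquad\text{for all }f.
\end{equation}
If $Z_f$ vanishes at $c(s)$, its linearization restricts to an endomorphism $A$ of $\xi$. Every $A$ arises from a combination of $x^2,xy,y^2,z$. For these $f$, equation \eqref{eq:ode} reads $\langle\lambda,A\dot c\rangle=\int g(Ae,e)\,dV_s$. So $\int e\otimes e\,dV_s$ has rank one, $V_s$ is concentrated on $\dot c$, and $\lambda|_\xi=\theta\,g(\dot c,\cdot)$.

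The vector $\theta\dot\lambda-\vec H(\lambda)$ is therefore vertical. By \eqref{eq:ode}, \eqref{eq:momentum} and homogeneity, it annihilates all the functions $\langle\cdot,Z_f\rangle$. Hence it vanishes. Thus $\theta^2=2H(\lambda)$ is constant, and $\lambda/\theta$ is the lift of a geodesic.
\end{proof}

\begin{lemma}\label{lem:slice}
Suppose that $V$ is $\theta$ times the axis in a tube around an open geodesic arc. Let $J$ be a compact subinterval of the axis, and let $\Lambda_j$ be an approximating sequence. Then $\theta$ is an integer, and the following hold.
\begin{enumerate}[(i)]
\item For large $j$, every slice of $\Lambda_j$ over $J$ has at least $\theta$ points.
\item By modifying $\Lambda_j$ inside the tube, we obtain an approximating sequence which over $J$ consists of $\theta$ graphs converging smoothly to the axis.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a compact interval $J'$ containing $J$ in its interior. Let $0\le\phi\le1$ vanish near $J'$ and equal one near the ends of the arc. With $\phi_t:=t+(1-t)\phi$, the maps
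\[
(x,y,z)\longmapsto(x,\;\phi_ty+\phi_t'z,\;\phi_tz),\qquad 0<t\le1,
\]
are contactomorphisms. They fix the axis and are smooth uniformly in $t$. So they preserve the class of approximating sequences, however $t$ depends on $j$.

Suppose that $\Lambda_j$ has a slice of $N_j$ points over the interior of $J'$. Squeezing over $J'$ by means of these maps gives a competitor of length
\[
L_n+(N_j-\theta)|J'|+o(1).
\]
Hence $\liminf N_j\ge\theta$ for every choice of slices. By the coarea formula, the average number of points in a slice over $J'$ tends to $\theta$. So some choice has $N_j\to\theta$. This proves integrality and (i), and the squeezed links for that choice give (ii).
\end{proof}

\begin{defi}
A point of $\Sigma$ is \emph{regular} if, in a neighbourhood of it, $V$ is a finite sum of geodesic arcs that have positive integer multiplicities and no endpoints there. The remaining points form a compact set $S$. An \emph{edge} is a maximal geodesic in $\Sigma\setminus S$ that has positive multiplicity in $V$.
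\end{defi}

The multiplicity is constant along an edge, and the total length of the edges is at most $L_n$. Each edge is a closed geodesic or has both ends in $S$. Since closed geodesics have length at least $\ell_0$, Theorem \ref{thm:D} will follow once we show that $S=\emptyset$.

\subsection{Isolated singular points}

Stationarity alone allows strands to hook around each other. We exclude this by reconnecting them. To ensure that only finitely many reconnections occur, we move all strands along a single contact flow.

\begin{prop}\label{prop:isolated}
The set $S$ has no isolated points.
\end{prop}

\begin{proof}
Suppose that $p$ is isolated in $S$. An edge that comes close to $p$ is closed, or is a loop at $p$, or reaches $S\setminus\{p\}$. Its length is thus bounded below, and there are finitely many such edges. Near $p$ we therefore have $V=\sum m_a\gamma_a$, where the $\gamma_a$ are geodesics that start at $p$ and are otherwise disjoint. Let $\lambda_a$ be their initial covectors. Counted with multiplicity, the $\lambda_a$ cannot be grouped into opposite pairs, since $p$ is not regular.

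\smallskip\noindent\textbf{1. The flow.}
Choose a contact vector field $Z$, transverse to $\xi$ near $p$, and a constant $c>0$ such that
\[
|\langle\lambda_a+\lambda_b,Z(p)\rangle|\ge2c\qquad\text{whenever }\lambda_a+\lambda_b\ne0.
\]
Near $p$, the field $Z$ is the Reeb field of some contact form. For small $r$ we can thus choose disjoint tubes along the arcs $\gamma_a((0,3r))$ in which $Z=\partial_z$. In each tube, replace $Z$ by $\phi\,\partial_z+\phi'\partial_y$. Here $\phi(x)$ equals one for $x\le r/2$, is positive for $x<r$, and vanishes for $x\ge r$. The new field, still called $Z$, is contact and preserves $x$.

Fix a small $\rho>0$. By Lemma \ref{lem:slice}(ii), take an approximating sequence $\Lambda_j$ which over $[\rho,2r]$ consists, in the tube of $\gamma_a$, of $m_a$ graphs converging to the axis. The \emph{inner part} of a link is the part near $p$ cut off by the slices $x=r$. Its components are called \emph{strands}. Choose $\eta_j\to0$ with
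\[
\ell(\Lambda_j)<L_n+c\eta_j.
\]

A \emph{chord} is an orbit segment of $Z$, of duration in $(0,2\eta_j]$, with both ends in the interior of the inner part. There are no chords near $x=r$, because the graphs are disjoint, $Z$ vanishes at $x=r$, and $Z$ preserves $x$. Elsewhere on the inner part, $Z$ is a Reeb field. After a generic small Legendrian perturbation, the chords are non-degenerate, finite in number, and have pairwise distinct endpoints.

\smallskip\noindent\textbf{2. Moving and reconnecting.}
Choose a strand and move it by the flow of $Z$ or $-Z$, keeping the rest of the link fixed. When it meets another strand, perform at each double point a reconnection that keeps $v\ge n$, as Proposition \ref{prop:v}(iii) allows. Then choose a strand again. Continue until the total elapsed time is $\eta_j$. Step 4 specifies the choices.

We leave the two corners of a reconnection unrounded. They remain on one orbit of $Z$, and their projections along $Z$ occupy opposite sectors. So they can be rounded at any later moment, and the resulting link type does not depend on their relative height.

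At every moment, the configuration is obtained by cutting $\Lambda_j$ at the ends of the chords already used, moving each piece along $Z$ for a time at most $\eta_j$, and regluing. A new collision is thus the collapse of an unused chord, and its two tangent lines differ. Hence there are only finitely many reconnections, and the process reaches time $\eta_j$. Since $\eta_j\to0$, the rounded configurations at any chosen moments form an approximating sequence.

\smallskip\noindent\textbf{3. No strand turns back in a tube.}
When two graphs collide over $[\rho,r]$, one reconnection gives two graphs again. The other gives a slice with $m_a-2$ points. If the second occurred for infinitely many $j$, stopping at its first occurrence would contradict Lemma \ref{lem:slice}(i). So for large $j$, the configuration over $[\rho,r]$ always consists of $m_a$ piecewise smooth graphs whose points and tangents are close to those of the axis.

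\smallskip\noindent\textbf{4. The gain in length.}
A strand with ends in the tubes of $\gamma_a$ and $\gamma_b$ consists of two such graphs and a part near $p$ of length $O(\rho)+o(1)$. By \eqref{eq:momentum}, its first variation under $Z$ is
\[
-\langle\lambda_a+\lambda_b,Z(p)\rangle+O(\rho)+o(1).
\]
The strands pair off the ends, so at least one strand has $\lambda_a+\lambda_b\ne0$. If $\rho$ is small and $j$ is large, one of the fields $\pm Z$ shortens this strand at rate at least $c$ until the next collision. We always make such a choice. The final link has $v\ge n$ and length less than $L_n$, a contradiction.
\end{proof}

\subsection{Removal of the singular set}

\begin{prop}\label{prop:empty}
The set $S$ is empty.
\end{prop}

\begin{proof}
Otherwise $S$ is a non-empty perfect set. Since $I$ is lower semicontinuous, the continuity points of $I|_S$ are residual in $S$. There are countably many edges. So we can fix a continuity point $p_0\in S$ that is not an end of any edge. Edges that approach $p_0$ then have lengths tending to zero, and both their ends lie in $S$. All blow-ups below have centres tending to $p_0$.

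\smallskip\noindent\textbf{1. Blow-ups at points of $S$ are radial.}
Let $p_i\in S$ tend to $p_0$. We have $I(p_i)\to I(p_0)$. Fatou's lemma on the complements of small balls about $p_0$ then gives
\[
\int_{B_{r_i}(p_i)}\cE_{p_i}\,dV\to0\qquad\text{whenever }r_i\to0.
\]
These integrals are scale invariant. Hence every blow-up at the points $p_i$ is tangent to horizontal lines through the origin. The same holds for any other point in the limit of $S$. Consequently:
\begin{equation}\label{eq:two}
\text{if the limit of $S$ has two points, the blow-up is carried by one horizontal line.}
\end{equation}

Consider arcs of edges, of length comparable with $r_i$, at distance $O(r_i)$ from $p_i$. If $r_i|h_0|\to\infty$ on them, their directions equidistribute in the limit. If $r_ih_0$ has a finite non-zero limit, they converge to a helix. Neither limit is radial. So $r_ih_0\to0$, and the arcs converge, together with their lifts, to a segment of a line through the origin.

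In particular, edges near $p_0$ are asymptotically straight at the scale of their own length. They are then straight at all smaller scales, with the same limiting direction.

\smallskip\noindent\textbf{2. Edges stay away from $S$.}
For an edge $\gamma:(0,T)\to\Sigma$ close enough to $p_0$, we claim that
\begin{equation}\label{eq:away}
\delta(s):=d(\gamma(s),S)\ge\tfrac12\min\{s,T-s\}.
\end{equation}
Blow up at scale $\delta(s)$, at a point of $S$ nearest to $\gamma(s)$. The arc $\gamma([s-\delta(s),s+\delta(s)])$ tends to a radial segment of length two whose midpoint has distance one from the origin. One of its ends is therefore the origin. Hence, for edges close to $p_0$, one of the numbers $\delta(s\pm\delta(s))$ is at most $\delta(s)/2$. Iterating, we find a zero of $\delta$ within $2\delta(s)$ of $s$. The only zeros are $0$ and $T$, which proves \eqref{eq:away}.

\smallskip\noindent\textbf{3. Blow-ups at points of $S$ are lines.}
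We first show that such a blow-up is carried by one line. By \eqref{eq:two}, we may assume that the limit of $S$ is the origin alone. Take two other points of the support. They are limits of points on edges $\gamma_i$ and $\gamma_i'$. By \eqref{eq:away}, each of these edges has an end that tends to the origin. Its other end must escape to infinity, so its length is much larger than $r_i$.

Blow up at the scale of the shorter of the two edges. Both ends of that edge appear in the limit, so \eqref{eq:two} shows that the two edges have the same limiting direction up to sign. The two chosen points are thus collinear with the origin.

The blow-up is non-zero, stationary and tangent to one line, say the $x$-axis. Testing stationarity with $f=y\,\phi(x)$ shows that its density is constant. So its support is the whole line.

\smallskip\noindent\textbf{4. All blow-ups at points of $\Sigma$ are lines.}
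Let the centres be $q_i\in\Sigma$, and put $d_i:=d(q_i,S)$. If $d_i=O(r_i)$, Step 3 applies. So assume $r_i=o(d_i)$. It suffices to show that two distinct edges $\gamma,\gamma'$ cannot both pass within $o(d_i)$ of $q_i$. Suppose that they do, at parameters $s$ and $s'$. We suppress the index $i$.

At scale $d_i$ both edges are radial from the same point. We may therefore orient them to have the same limiting direction. Say $s'\le s$, and note that $s'\ge(1-o(1))d_i$. At scale $s'$, the arcs $\gamma([s-s',s])$ and $\gamma'([0,s'])$ have the same limit. So $d(\gamma(s-s'),S)=o(s')$, and \eqref{eq:away} gives $s-s'=o(s')$. The initial points of the two edges are thus at a distance $\rho=o(s')$.

If $\rho>0$, blow up at scale $\rho$. By \eqref{eq:two}, the edges become two rays of one line, with the same direction and different origins. One ray then contains the origin of the other, which contradicts \eqref{eq:away}. So the initial points coincide. By symmetry, the final points coincide too.

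At the scale of their length, both edges now converge with their lifts to the same straight segment, which has no conjugate points. The exponential maps of the rescaled metrics are injective on a fixed neighbourhood of its covector. Hence $\gamma=\gamma'$, a contradiction.

\smallskip\noindent\textbf{5. Conclusion.}
Horizontal lines are isometric to $\R$. So for every $\varepsilon>0$, all sufficiently small balls of $(\Sigma,d)$ near $p_0$ are $\varepsilon r$-close to intervals in the Gromov--Hausdorff sense, where $r$ is the radius. By the metric Reifenberg theorem \cite[Appendix~1]{CC}, a complete metric space with this property for small $\varepsilon$ is homeomorphic to an interval near $p_0$. Lemmas \ref{lem:arc} and \ref{lem:slice} now show that $p_0$ is regular, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{thm:D}.

\section{Satellites and cables}\label{sec:cables}

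Assume that $\tM=S^3$. Fix disjoint embedded closed geodesics $\gamma_1,\dots,\gamma_p$, with disjoint tubes. A \emph{satellite of type} $m=(m_1,\dots,m_p)\ne0$ is a Legendrian link in the union of the tubes that has a slice of $m_i$ points in the $i$-th tube. Put
\[
|m|:=\sum_i m_i\,\ell(\gamma_i).
\]
By squeezing, a satellite of type $m$ is isotopic to links of length arbitrarily close to $|m|$.

\subsection{A linear bound for the defect}

\begin{lemma}\label{lem:linear}
There is a constant $C$ such that $v(\Lambda)\le C|m|$ for every $m$ and every satellite $\Lambda$ of type $m$.
\end{lemma}

\begin{proof}
Realize the link type of $\bigcup\gamma_i$ by a Legendrian link $\bigcup\gamma_i'$ in the standard $\R^3$. After stabilizing, we have $\tb(\gamma_i')=\tb(\gamma_i)-n_i$ with $n_i\ge0$. Copy the fronts of $\Lambda$ into tubes around the $\gamma_i'$, and insert $n_i$ positive full twists at the slice of $m_i$ points. The resulting link $\Lambda'$ has the same smooth type as $\Lambda$.

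A full twist drawn in a front differs from a full twist of the tube by one negative turn in the framing of each strand. So $\tb(\Lambda')=\tb(\Lambda)-\sum n_im_i$. Since $v(\Lambda')\le0$, we get $v(\Lambda)\le\sum n_im_i$.
\end{proof}

\subsection{Shortening parallel copies}

\begin{lemma}\label{lem:cable}
Suppose that the $k$-th iterate of every $\gamma_i$ is unstable. There is $\varepsilon>0$ such that, for every $m$ and every satellite $\Lambda$ of type $m$, some Legendrian link $\Lambda'$ satisfies
\[
v(\Lambda')\ge k\,v(\Lambda),\qquad \ell(\Lambda')\le(1-\varepsilon)\,k\,|m|.
\]
\end{lemma}

\begin{proof}
Contract $\Lambda$ towards the axes, and take $k$ disjoint translates in the $z$-direction. By Proposition \ref{prop:v}(iv), their union has defect at least $k\,v(\Lambda)$. We modify it in each tube separately, without decreasing $v$. A tube with $m_i=0$ contributes arbitrarily little length after squeezing. So fix a tube with axis $\gamma$, and write $m\ge1$ for its multiplicity.

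By instability, some graph $\Gamma$ over the $k$-fold cover of the axis has
\[
\ell(\Gamma)<k\,\ell(\gamma).
\]
We may assume that its front has only transverse double points, with distinct $x$-coordinates. The curve $\Gamma$ does not depend on $\Lambda$. Order the $k$ sheets of its front by height, and assign to them the $k$ copies of $\Lambda$ in the same order. Outside a short interval that avoids the crossings of $\Gamma$, we may take each copy to be a \emph{bundle} of $m$ parallel strands.

\smallskip\noindent\textbf{1. Exchanging two bundles.}
Fix a crossing of $\Gamma$, and consider the two adjacent bundles whose sheets meet there. If these bundles crossed, their fronts would form a grid of $m^2$ crossings, which we order from left to right. We try to build this grid one crossing at a time, by applying Corollary \ref{cor:front} just to the right of the part already built.

If the corollary gives a crossing, we keep it. If it gives two cusps, the right cusp terminates two strands at that point of the grid. We slide the left cusp to the right of the grid, and skip all later crossings that involve the terminated strands. At the end, for some $0\le t\le m$, the front consists of the following pieces from left to right:
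\begin{itemize}
\item the grid, in which $t$ strands of each bundle end in $t$ right cusps;
\item $2m-2t$ parallel strands;
\item $t$ left cusps, with no further crossings.
\end{itemize}
We do this at every crossing of $\Gamma$. Let $\delta>0$ be a constant, chosen below.

\smallskip\noindent\textbf{2. Some crossing has $t>\delta m$.}
Then the new link has a slice of $km-2t$ points. Squeezing makes its length in the tube less than $(k-2\delta)\,m\,\ell(\gamma)$.

\smallskip\noindent\textbf{3. Every crossing has $t\le\delta m$.}
Draw the bundles along $\Gamma$, as close to it as we like, and squeeze the tangle on each sheet. We estimate the additional length near one crossing.

A right cusp joins two strands whose slopes are close to those of the two branches of $\Gamma$. It can be drawn arbitrarily close to the crossing with monotone slope, so its length is bounded in terms of $\Gamma$. Draw each left cusp inside one of the two outgoing bundles. These bundles then have $m+t'$ and $m-t'$ strands, with $|t'|\le t$. Transfer $|t'|$ strands from the larger bundle to the smaller, along a fixed smooth graph that leaves one branch and joins the other.

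The additional length is at most $Ct$, where $C$ depends only on $\Gamma$ and the tube. So the total length in the tube is at most $m\bigl(\ell(\Gamma)+C'\delta\bigr)$.

\smallskip
Choose $\delta$ with $\ell(\Gamma)+C'\delta<k\,\ell(\gamma)$. In both cases the length is at most a fixed fraction, smaller than one, of $km\,\ell(\gamma)$. Summing over the tubes proves the lemma.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first observe that \emph{for generic $g$, the geodesics of Theorem \ref{thm:D} are stable}. They are embedded and disjoint by Lemma \ref{lem:generic}. Given a periodic function $u$ on one of them, cut off the contact Hamiltonian $u(x)$ in a thin tube. Its flow moves that geodesic to the graph of $tu$ and fixes the others. It cannot decrease the mass of $V$, so $Q(u)\ge0$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
(i) Choose generic metrics $g_j\to g$. Since $v(\partial D)=1$, Theorem \ref{thm:D} gives stable closed $g_j$-geodesics in $\tM$, of lengths between $\ell_0$ and $\ell_{g_j}(\partial D)$. After applying deck transformations, Lemma \ref{lem:conj} gives a subsequence that converges to a closed $g$-geodesic. The inequality $Q\ge0$ and the length bound pass to the limit.

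(ii) We have $\tM=S^3$ by the Poincar\'e conjecture. Suppose that the stable closed geodesics have bounded length. By Lemma \ref{lem:conj}, they form a compact family. They are non-degenerate, so they are finite in number. Let $\gamma_1,\dots,\gamma_p$ be the stable prime ones, and choose $k$ so large that all their $k$-th iterates are unstable.

For each $n$, Theorem \ref{thm:D} and Lemma \ref{lem:slice} give a satellite of these geodesics with $v\ge n$ and $|m|=L_n$. Lemmas \ref{lem:linear} and \ref{lem:cable} yield
\[
n\le C L_n,\qquad L_{kn}\le(1-\varepsilon)\,k\,L_n,
\]
with $C$ and $\varepsilon$ independent of $n$. Therefore $k^j\le C(1-\varepsilon)^jk^jL_1$ for all $j$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\tM$ were not compact, we could take minimizing segments of lengths tending to infinity. By Lemma \ref{lem:conj}, they would produce a complete geodesic without conjugate points. So $\tM$ is compact, and hence diffeomorphic to $S^3$.

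Suppose that $\tM$ is overtwisted, and choose generic metrics $g_j\to g$. By Theorem \ref{thm:C}(ii), the metric $g_j$ has a stable closed geodesic of length at least $2j$. This geodesic has no conjugate pair in $(-j,j)$. Lemma \ref{lem:conj} again produces a complete $g$-geodesic without conjugate points, a contradiction.

Thus $\tM$ is a tight three-sphere. By Eliashberg's uniqueness theorem \cite{El}, it is contactomorphic to the standard one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
In a tube, a Jacobi field $Y$ corresponds to the function $u=\omega(Y)$. By the structural equations of the canonical frame, these functions solve
\[
(u'''+R_au')'-R_cu=0,
\]
see the proof of \cite[Thm.~C]{ABBR}. The Euler--Lagrange operator of $Q$ has the same solutions and the same leading coefficient. Hence, for compactly supported $u$,
\[
Q(u)=\int\Bigl((u'')^2-R_a(u')^2-R_cu^2\Bigr)\,ds.
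\]

Suppose that a complete geodesic has no conjugate points. By Lemma \ref{lem:conj}, its lift stays in a compact set. Along it, $R_a$ is therefore bounded, and $tR_a+R_c\ge t^2+c$ for some $c>0$. Take a non-zero real bump function $\phi$, and set $u(s)=\phi(s/T)\,e^{i\sqrt t\,s}$. Then
\[
Q(\Re u)+Q(\Im u)\le-c\,T\int\phi^2+O(1),
\]
which is negative for large $T$. This contradicts Jacobi's criterion, so Theorem \ref{thm:A} applies.
\end{proof}

\appendix
\section{Generic metrics}\label{app}

Non-degeneracy is a case of the bumpy metric theorem of Aslani and Zhang \cite{AZ}. We include the argument in our setting, since we also need disjointness.

\begin{proof}[Proof of Lemma \ref{lem:generic}]
A prime closed geodesic has finitely many multiple points. Let $\psi$ vanish along it and be supported near a simple subarc. The family $e^{2t\psi}g$ changes the first variation of length at the rate
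\[
u\longmapsto\int(\psi_zu+\psi_yu')\,dx.
\]
A non-zero element $u$ of the kernel of $Q$ vanishes on no interval, so this integral is non-zero for a suitable $\psi$. This is the transversality condition needed to apply Sard's theorem to finite-dimensional families of conformal factors. It follows that all prime closed geodesics are non-degenerate for a residual set of metrics.

By the implicit function theorem and second countability, all non-degenerate prime closed geodesics lie on countably many continuous branches $g\mapsto\gamma(g)$, each defined on an open set of metrics. For one branch, or two distinct branches, the remaining conditions are open. These are embeddedness, disjointness, and non-degeneracy of a given iterate. By Baire's theorem, it suffices to show that each is dense.

Geodesics form a four-parameter family, and those meeting a given curve form a three-parameter family. We can therefore replace the short arcs through the multiple points by nearby geodesic arcs that are pairwise disjoint. Join them to the original curves by small graphs over simple subarcs. Lift each new curve $c$ to covectors $\lambda$ with $\lambda|_\xi=g(\dot c,\cdot)$, interpolating the component $h_0$ on the joining arcs.

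The error $\dot\lambda-\vec H(\lambda)$ is small and vertical, so it is a covector $\beta$ along $c$. It is supported on the joining arcs, and $\beta(\dot c)=0$ because $H(\lambda)$ is constant. Choose a small function $\psi$, supported near these arcs, with $\psi=0$ and $d\psi=\beta$ along $c$. The new curves are closed geodesics of $e^{2\psi}g$, and by local uniqueness they lie on the given branches. This proves that embeddedness and disjointness are dense.

Finally, near an embedded closed geodesic, multiply $g$ by $1+\varepsilon z^2$. The curve remains a geodesic, and $\varepsilon\int u^2$ is added to $Q$. Since the spectrum is discrete, a given iterate is non-degenerate for all small $\varepsilon\ne0$.
\end{proof}

\end{document}
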